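\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remar}[theorem]{Remark}
\newenvironment{remark}{\begin{remar}\rm}{\end{remar}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\SL}{\mathsf{L}}
\newcommand{\SD}{\mathsf{D}}
\newcommand{\Arf}{\mathrm{Arf}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}

\title{Finite type invariants of homology cobordism and the vanishing of the higher-order Arf invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
J.~Conant, R.~Schneiderman and P.~Teichner classified links up to Whitney towers in the $4$-ball in terms of Milnor invariants and of a sequence of $2$-torsion invariants $\Arf_k$. The first one is the classical Arf invariant. They conjectured that all the others are non-trivial.

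We prove that $\Arf_k$ vanishes for every $k\geq 2$. This allows us to determine, with arbitrary coefficients, the finite type information that survives homology cobordism. For string links, it consists of the Milnor and Arf invariants. For homology cylinders, it consists of the Johnson and Birman--Craggs homomorphisms. Two closed $3$-manifolds are related by homology cobordisms and degree $2q-2$ clover surgeries if and only if they are spin bordant, with signature zero, over the $q$-th lower central quotient of their fundamental groups.

\medskip\noindent{\bf Keywords:} finite type invariants, clovers, claspers, homology handlebodies, homology cobordism, Whitney towers, Arf invariant, Rochlin invariant
\end{abstract}

\section{Introduction}

Ohtsuki \cite{oht} defined finite type invariants of homology $3$-spheres, and Goussarov and Habiro extended the theory to all $3$-manifolds by means of clovers, or claspers \cite{ggp,hab}. For homology spheres and real coefficients, the configuration space invariant of Kontsevich, Kuperberg and Thurston is universal \cite{kt}. Lescop's splitting formulae \cite{les} express its behaviour under Lagrangian-preserving replacements of homology handlebodies in terms of intersection and linking forms.

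It is natural to ask which finite type invariants are four-dimensional, that is, invariant under homology cobordism or under concordance. With real coefficients the answer is known: diagrams with loops disappear, and trees correspond to Milnor invariants and Johnson homomorphisms \cite{hm,gl,lev1}. But real coefficients miss some of the most useful invariants. The Casson invariant is not invariant under homology cobordism, whereas its reduction mod $2$, the Rochlin invariant, is. For knots, Ng \cite{ng} proved that only the Arf invariant survives.

Levine \cite{lev1,lev2} began the study of the integral problem. Conant, Schneiderman and Teichner solved it for links, string links and homology cylinders, up to one family of $2$-torsion classes \cite{cst1,cst2,cst3,cst4}. These classes define the {\em higher-order Arf invariants} $\Arf_k$, with values in a quotient of $\ZZ/2\otimes\SL_k$, where $\SL_k$ is the degree $k$ part of the free Lie algebra. They conjectured that the quotient is the whole group. The first open case was whether the Bing double of the figure-eight knot bounds a twisted Whitney tower of order $7$ in $B^4$. Cha \cite{cha} proved that these obstructions disappear if $B^4$ may be replaced by a rational homology ball. To our knowledge, the problem in $B^4$ was open for every $k\geq2$.

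In this article, we show that the conjecture fails for every $k\geq 2$: the invariant $\Arf_k$ is zero. This is Theorem~\ref{thmarf}. It completes the classification for string links and homology cylinders, which is stated in Theorems~\ref{thmstring} and~\ref{thmcyl}. We then treat all closed $3$-manifolds in Theorem~\ref{thmclosed}. The closest earlier results for closed manifolds are Massuyeau's description of $Y_2$-equivalence \cite{mas}, and the description by Cochran, Gerges and Orr \cite{cgo} of a coarser surgery relation by oriented bordism over nilpotent quotients.

The proof of Theorem~\ref{thmarf} is short, because it relies on the obstruction theory of \cite{cst1,cst3}. The new point is the following one. A Bing double of a knot $K$ is obtained from an unlink by tying $K$ into parallel strands of {\em a single component}. We apply the obstruction theory to these strands as if they were different components, and only afterwards give them the same label. This produces a second Whitney tower, whose invariant differs from that of the usual one. Section~\ref{secsketch} reduces the theorem to a proposition about $2$-spheres in $S^4$, which is proved in Section~\ref{sectwo}. The applications occupy Sections~\ref{seccyl} and~\ref{secclosed}.

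\section{Statement of the main results}

Manifolds are smooth, compact and oriented. Links and string links are ordered and zero-framed. The lower central series of a group $G$ is $\gamma_1G=G$, $\gamma_{q+1}G=[G,\gamma_qG]$.

\subsection{Tree Jacobi diagrams}

Let $V$ be a free abelian group with basis $x_1,\dots,x_m$, and let $\bigoplus_k\SL_k$ be the free Lie algebra on $V$ over $\ZZ$. Set
$$\SD_n=\mathrm{Ker}\left([\,,]:V\otimes\SL_{n+1}\longrightarrow\SL_{n+2}\right).$$

Trees are unitrivalent, with oriented trivalent vertices. The {\em degree} of a tree is its number of trivalent vertices. Let $\CT_n$ be the abelian group generated by the degree $n$ trees with leaves labelled in $\{1,\dots,m\}$, modulo AS and IHX. It is generated by the {\em linear} trees, whose trivalent vertices all lie on one path.

A rooted tree with $k$ labelled leaves represents a bracket in $\SL_k$. For rooted trees $I$ and $J$, let $(I,J)$ be the rooted tree that represents their bracket, and let $\langle I,J\rangle$ be the unrooted tree obtained by joining their roots. Define $\eta_n:\CT_n\to\SD_n$ by
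$$\eta_n(t)=\sum_v x_{\ell(v)}\otimes t_v .$$
Here $v$ runs over the leaves of $t$, $\ell(v)$ is the label of $v$, and $t_v$ is $t$ rooted at $v$. The map $\eta_n$ is onto for odd $n$, and the cokernel of $\eta_{2j}$ is $\ZZ/2\otimes\SL_{j+1}$ \cite{lev2}.

\subsection{Clovers and homology cobordisms}

The {\em degree} of a clover, or graph clasper, is its number of trivalent vertices. Surgeries on tree clovers of degree $n$ generate {\em $Y_n$-equivalence}. This relation becomes finer when $n$ increases, and it preserves all finite type invariants of Goussarov--Habiro degree less than $n$, with values in any abelian group \cite{ggp,hab}.

Say that two $3$-manifolds with the same boundary are {\em $Y_n$-cobordant} if they are related by a finite sequence of $Y_n$-equivalences and of integral homology cobordisms that are products along the boundary. A finite type invariant of degree less than $n$ that is invariant under homology cobordism is therefore an invariant of $Y_n$-cobordism.

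A tree clover for a string link is {\em simple} if its leaves are small zero-framed meridians of the strands. Two string links are {\em $C_{n+1}$-concordant} if they are related by concordances and by surgeries on simple tree clovers of degree $n$. A Vassiliev invariant of degree at most $n$ that is invariant under concordance is an invariant of $C_{n+1}$-concordance \cite{hab}.

\subsection{Milnor invariants of homology handlebodies}
\label{submilnor}

Let $H$ be a handlebody of genus $m$, and let $V=H_1(H)$. Let $a_1,\dots,a_m$ be the boundaries of a system of meridian discs, dual to generators $x_1,\dots,x_m$ of $\pi_1(H)$. Let $A$ be an integral homology handlebody with $\partial A=\partial H$ and with the same Lagrangian as $H$. By Stallings' theorem \cite{sta}, the lower central quotients of $G=\pi_1(A)$ are free nilpotent, and $\gamma_kG/\gamma_{k+1}G=\SL_k$. When all the $a_i$ belong to $\gamma_{n+1}G$, set
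$$\mu_n(A)=\sum_i x_i\otimes[a_i]\in\SD_n .$$
Thus $\mu_1$ is always defined, and $\mu_{n+1}$ is defined when $\mu_n=0$. These invariants do not depend on the disc system. Indeed, if $N$ is the kernel of $\pi_1(\partial H)\to\pi_1(H)$, then $N/[N,\pi_1(\partial H)]$ is the Lagrangian, and $\mu_n(A)$ is the natural map from this group to $\SL_{n+1}$.

There are two classical ways of looking at $H$, compared by Habegger \cite{hbg}.

First, $H$ is the exterior of the trivial string link. The exterior $E(\sigma)$ of a string link $\sigma$ with zero linking numbers is then a homology handlebody as above. Up to sign, $\mu_n(\sigma)=\mu_n(E(\sigma))$ collects the Milnor invariants of length $n+2$. We use the same notation for links, and we let $\mu_0$ denote the linking matrix.

Second, when $m=2g$, $H$ is the product of an interval and of a genus $g$ surface with one boundary component. The manifolds $A$ are then the homology cylinders that act trivially on homology, and $\mu_n$ is the $n$-th Johnson homomorphism, up to sign. Their homology cobordism classes form a group $\CH$. The classes that are $Y_n$-cobordant to $H$ form a normal subgroup $Y_n\CH$. Every embedding of $H$ in $S^3$ yields a homology sphere, obtained by replacing $H$ by $A$. The Birman--Craggs homomorphism $\beta(A)$ records the Rochlin invariants of all these spheres \cite{mm}.

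\subsection{Whitney towers}

Properly immersed framed surfaces in a $4$-manifold have {\em order} $0$. An intersection point between surfaces of orders $a$ and $b$ has order $a+b$, and a Whitney disc that pairs two points of order $a$ has order $a+1$. A {\em Whitney tower of order $n$} consists of order $0$ surfaces, together with framed Whitney discs that pair all intersection points of order less than $n$.

In a {\em twisted} Whitney tower of order $2j$, the Whitney discs of order at least $j$ need not be framed. A twisted Whitney tower of odd order is an ordinary one. A link in $S^3$ {\em bounds} a tower if its components bound the order $0$ surfaces, and if these are discs in $B^4$. See \cite{cst1} for details.

\subsection{Statement of the theorems}

\begin{theorem}
\label{thmarf}
The invariants $\Arf_k$ vanish for all $k\geq2$. More precisely, for $n\geq0$, a link bounds a twisted Whitney tower of order $n+1$ if and only if its Milnor invariants of length at most $n+2$ vanish and, when $n\geq2$, the Arf invariants of its components vanish.
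\end{theorem}

For example, a boundary link whose components have Arf invariant zero bounds Whitney towers of all orders. The case of knots is due to Schneiderman \cite{sch}.

\begin{theorem}
\label{thmstring}
Let $n\geq2$. A string link $\sigma$ is $C_{n+1}$-concordant to the trivial one if and only if the Arf invariants of its components vanish, $\mu_j(\sigma)=0$ for $j<n$, and $\mu_n(\sigma)\in\eta_n(\CT_n)$.

In particular, a Vassiliev invariant of degree at most $n$ that is invariant under concordance, with values in any abelian group, is determined by the Milnor invariants of length at most $n+2$ and by the Arf invariants of the components.
\end{theorem}

This is an integral counterpart of the theorem of Habegger and Masbaum \cite{hm}. Low degrees were treated by Meilhan and Yasuhara \cite{my}.

\begin{theorem}
\label{thmcyl}
Let $n\geq2$. An element $A$ of $\CH$ belongs to $Y_n\CH$ if and only if $\beta(A)=0$, $\mu_j(A)=0$ for $j<n$, and $\mu_n(A)\in\eta_n(\CT_n)$.

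In particular, $Y_n\CH/Y_{n+1}\CH\cong\eta_n(\CT_n)$ for even $n$, and for $n=2j-1\geq3$ there is an exact sequence
$$0\longrightarrow\ZZ/2\otimes\SL_{j+1}\longrightarrow Y_n\CH/Y_{n+1}\CH\stackrel{\mu_n}{\longrightarrow}\SD_n\longrightarrow0 .$$
\end{theorem}

These graded groups were computed in \cite{cst4}, except when $n\equiv1$ mod $4$.

\begin{theorem}
\label{thmclosed}
Let $q\geq2$. Two closed connected $3$-manifolds $M$ and $M'$ are $Y_{2q-2}$-cobordant if and only if they satisfy the following condition.
\begin{itemize}
\item[$(S_q)$] There exist a connected spin cobordism $W$ from $M$ to $M'$ with signature zero, and a homomorphism from $\pi_1(W)$ to a group $\Gamma$, whose restrictions to $\pi_1(M)$ and $\pi_1(M')$ are onto, with kernels $\gamma_q\pi_1(M)$ and $\gamma_q\pi_1(M')$.
\end{itemize}
\end{theorem}

Since one may add $K3$ surfaces to $W$, condition $(S_q)$ says that $M$ and $M'$, with suitable spin structures, have the same class in $\Omega_3^{\rm spin}(\Gamma)$ and the same Rochlin invariant mod $16$. These data therefore determine every homology cobordism invariant of finite type degree less than $2q-2$. When $H_1(M)$ is cyclic, $\gamma_q\pi_1(M)=\gamma_2\pi_1(M)$ for all $q\geq2$, and we get the following corollary.

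\begin{corollary}
Two $Y_2$-equivalent closed $3$-manifolds with cyclic first homology are $Y_n$-cobordant for all $n$.
\end{corollary}

\section{Sketch of the proof of Theorem~\ref{thmarf}}
\label{secsketch}

\subsection{Review of the obstruction theory}

A twisted Whitney tower $\CW$ of order $n$, on surfaces labelled $1,\dots,m$, has an intersection invariant $\tau_n(\CW)$ in an abelian group $\CT^\infty_n(m)$. It is a sum of two kinds of terms. Each order $n$ intersection point contributes a signed tree of degree $n$. When $n$ is even, each Whitney disc of order $n/2$ contributes $\omega\cdot I^\infty$, where $\omega$ is its twisting and $I^\infty$ is a symbol attached to its rooted tree $I$. The leaves are labelled by the order $0$ surfaces involved. The relations of $\CT^\infty_n(m)$ are compatible with arbitrary maps between sets of labels.

We use the following results of Conant, Schneiderman and Teichner.

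\begin{enumerate}
\item[(W1)] A link bounds a twisted tower of order $n+1$ if and only if it bounds a twisted tower $\CW$ of order $n$ with $\tau_n(\CW)=0$. It then also bounds an untwisted tower of order $n$ \cite{cst1}.

\item[(W2)] There is a surjection $\eta^\infty_n:\CT^\infty_n(m)\to\SD_n$, given by $\eta_n$ on ordinary trees, with the following property. If $L$ bounds a twisted tower $\CW$ of order $n$, then $\mu_j(L)=0$ for $j<n$, and $\mu_n(L)=\eta_n^\infty(\tau_n(\CW))$. For $n\geq1$, every element of $\CT^\infty_n(m)$ is the invariant of a tower bounded by some link \cite{cst1,cst3}.

\item[(W3)] The map $\eta^\infty_n$ is injective unless $n=4k-2$. In that case, its kernel is isomorphic to $\ZZ/2\otimes\SL_k$, by the map $1\otimes J\mapsto(J,J)^\infty$ \cite{cst1,cst2,cst3}.

\item[(W4)] If $L$ bounds a twisted tower $\CW$ of order $2$ and $\mu_2(L)=0$, then $\tau_2(\CW)=\sum_i\Arf(L_i)\,(i,i)^\infty$ \cite{cst3}.

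\item[(W5)] Let $K$ be the figure-eight knot. Let $J$ be a rooted tree whose $k$ leaves have the distinct labels $1,\dots,k$. The untwisted iterated Bing double $B_J(K)$ of $K$ with shape $J$ bounds a twisted tower of order $4k-2$ with invariant $(J,J)^\infty$ \cite{cst3}.

\item[(W6)] The closure of a string link bounds an untwisted tower of order $n$ if and only if the string link is $C_{n+1}$-concordant to the trivial one \cite{cst4}.
\end{enumerate}

The reason for (W5) is that $K$ bounds a twisted tower with invariant $(1,1)^\infty$, and that Bing doubling turns its order $0$ disc into a Whitney disc with rooted tree $J$.

The invariant $\Arf_k$ takes its values in the quotient of the kernel in (W3) by the invariants of those towers whose boundary also bounds a twisted tower of order $4k-1$.

The free Lie algebra on one generator is concentrated in degree one. Hence (W3) implies that
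\begin{equation}
\label{eqone}
\CT^\infty_{4k-2}(1)=0\qquad\mbox{for } k\geq2 .
\end{equation}

\subsection{Reduction to a statement about spheres}

The conditions of Theorem~\ref{thmarf} are necessary by (W1)--(W4). Their sufficiency is the following assertion, for all $n$.

\begin{itemize}
\item[$(P_n)$] Let $L$ be a link with any number of components. Assume that $\mu_j(L)=0$ for $j<n$ and, if $n\geq3$, that the components of $L$ have Arf invariant zero. Then $L$ bounds a twisted Whitney tower of order $n$.
\end{itemize}

\begin{proposition}
\label{propkey}
Let $k\geq2$ and $n=4k-2$, and assume $(P_n)$. Let $J$ be a rooted tree whose leaves have the distinct labels $1,\dots,k$. Then there are immersed framed $2$-spheres $S_1,\dots,S_k$ in $S^4$ that support a twisted Whitney tower of order $n$ with invariant $(J,J)^\infty$.
\end{proposition}

\noindent{\sc Proof of Theorem~\ref{thmarf}, assuming Proposition~\ref{propkey}:}
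We prove $(P_n)$ by induction. Every link bounds immersed framed discs, so $(P_0)$ holds. Assume $(P_n)$, and let $L$ satisfy the hypotheses of $(P_{n+1})$. Then $L$ bounds a twisted tower $\CW$ of order $n$, and $\tau_n(\CW)$ lies in the kernel of $\eta_n^\infty$ by (W2). If $n\not\equiv2$ mod $4$, or if $n=2$, then $\tau_n(\CW)=0$ by (W3) or (W4), and we conclude by (W1).

Let $n=4k-2$ with $k\geq2$. By (W3), $\tau_n(\CW)$ is a sum of terms $(J',J')^\infty$, each of order at most two. Each $J'$ is obtained from a tree $J$ as in the proposition by a relabelling $\ell:\{1,\dots,k\}\to\{1,\dots,m\}$.

Put the spheres of the proposition, with their tower, in a small ball of $B^4\setminus\CW$. Tube $S_i$ into the disc labelled $\ell(i)$, along disjoint arcs whose interiors miss both towers. This creates no intersection and changes no twisting. We obtain a twisted tower of order $n$ bounded by the same link $L$, with invariant $\tau_n(\CW)+(J',J')^\infty$. Doing this for every term gives a tower with invariant zero. By (W1), $(P_{n+1})$ holds, and $\Arf_k$ vanishes.
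\eop

\section{Two Whitney towers for one link}
\label{sectwo}

This section is devoted to the proof of Proposition~\ref{propkey}.

\subsection{Preliminaries}

\begin{lemma}
\label{lemlocal}
Let $U$ be an unlink that meets a cylinder $C=D^2\times[0,1]\subset S^3$ in $r$ vertical strands. Assume that all these strands belong to the first component of $U$. Their orientations are arbitrary. Let $\delta$ be an $r$-component string link whose closure bounds a twisted tower of order $n\geq1$. Let $U(\delta)$ be obtained from $U$ by replacing the $r$ strands by $\delta$.

Then $U(\delta)$ bounds a twisted tower of order $n$ in which the tree of every intersection point and of every Whitney disc has all its leaves labelled $1$.
\end{lemma}

\bp
Identify $B^4$ with $C\times[0,1]$. The closure of $\delta$ is the union of $\delta$ in $C\times\{1\}$, of the trivial string link in $C\times\{0\}$, and of $\partial\delta\times[0,1]$. The order $0$ discs of the given tower thus form an immersed concordance, fixed on the boundary, from the trivial string link to $\delta$. Extend it by the product $(U\setminus C)\times[0,1]$, to get an immersed concordance from $U$ to $U(\delta)$ in $S^3\times[0,1]$.

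The $r$ discs are now parts of the first annulus, and some of them have their orientation reversed. Such a reversal affects the signs of both points of a cancelling pair in the same way, and it preserves the property of a Whitney disc of being framed. The extension creates no intersection. Hence the Whitney discs form a twisted tower of order $n$ on the first annulus, disjoint from the other annuli, which are embedded. Cap off $U$ by disjoint embedded discs in a $4$-ball.
\eop

\begin{lemma}
\label{lemdisc}
Let $J$ have $k\geq2$ leaves, and let $P_J$ be the iterated Bing double of shape $J$ of the core of a solid torus. Some meridian disc of the solid torus meets $P_J$ only in its first component, and in an even number of points.
\end{lemma}

\bp
For each of the two components of the Bing double of the core, there is a meridian disc that meets this component twice and misses the other one. Choose the component from which the leaf $1$ descends. The disc meets a tubular neighborhood of this component in two meridian discs. By induction, these can be replaced by two parallel discs that meet only the first component of $P_J$. The final number of points is $2^d$, where $d\geq1$ is the number of trivalent vertices between the root and the leaf $1$.
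\eop

\subsection{Proof of Proposition~\ref{propkey}}

Embed the solid torus in $S^3$ in the standard way. Since $k\geq2$, the image $U$ of $P_J$ is an unlink. Thicken the disc of Lemma~\ref{lemdisc} to a cylinder $C$. It meets $U$ in an even number $r$ of strands, all on the first component.

Let $c$ be the string link made of $r$ untwisted parallel copies of the long figure-eight knot $K$. Replacing the strands of $C$ by $c$ ties the solid torus into the knot $K$, so that
$$U(c)=B_J(K).$$
Let $\delta$ be obtained from $c$ by tying a further local copy of $K$ in each strand, and set $L=U(\delta)$. Then $L$ is obtained from $B_J(K)$ by a connected sum of its first component with the knot $Q=K\sharp\cdots\sharp K$, which has $r$ summands. We construct two twisted towers of order $n$ bounded by $L$.

\medskip\noindent{\em The first tower.}
The knot $Q$ has Arf invariant zero, because $r$ is even. By $(P_n)$, it bounds a twisted tower of order $n$, whose invariant vanishes by (\ref{eqone}). Take the boundary connected sum of this tower with the tower of (W5). This gives a twisted tower $\CW_1$ of order $n$ bounded by $L$, with
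$$\tau_n(\CW_1)=(J,J)^\infty .$$

\noindent{\em The second tower.}
The closure of $\delta$ is a boundary link. Indeed, its components bound parallel copies of a Seifert surface of $K$, each summed along its boundary with a small Seifert surface of the local knot. All its Milnor invariants therefore vanish. Its components are copies of $K\sharp K$, and have Arf invariant zero. By $(P_n)$, applied to this $r$-component link, the closure of $\delta$ bounds a twisted tower of order $n$. Lemma~\ref{lemlocal} then provides a twisted tower $\CW_2$ of order $n$ bounded by $L$, whose trees only involve the label $1$.

\medskip
Glue the two copies of $B^4$ along $(S^3,L)$, after reversing the orientation of the second one. The order $0$ discs close up to immersed framed spheres $S_1,\dots,S_k$ in $S^4$, which support the twisted tower $\CW_1\cup\CW_2$ of order $n$. The contribution of $\CW_2$ to the invariant lies in the image of $\CT^\infty_n(1)$, and vanishes by (\ref{eqone}). The invariant is thus $(J,J)^\infty$.
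\eop

\begin{remark}
For $k=2$, the assertion $(P_6)$ was already known, and the argument shows directly that the Bing double of the figure-eight knot bounds a twisted tower of order $7$. It is essential to raise the order of the tower of $\delta$ before inserting it in $U$. If the order is raised afterwards, new intersections with the other components of $U$ may appear, and their trees are not controlled.
\end{remark}

\section{String links and homology cylinders}
\label{seccyl}

We need the following facts from clover theory.

\begin{enumerate}
\item[(C1)] For string links and for homology cylinders, $\mu_n$ is additive under stacking where it is defined, and it is invariant under concordance or homology cobordism. Surgery on disjoint degree $n$ tree clovers in $H$ that represent $t\in\CT_n$ yields $\mu_j=0$ for $j<n$, and $\mu_n=\pm\eta_n(t)$ \cite{gl,hab,lev1}.

\item[(C2)] For $n\geq2$, the class of this surgery in $Y_n\CH/Y_{n+1}\CH$ only depends on $t$. This defines a surjective homomorphism $\theta_n:\CT_n\to Y_n\CH/Y_{n+1}\CH$ \cite{lev1}; see also \cite{cst4}.

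\item[(C3)] The homomorphism $\beta$ is invariant under $Y_2$-equivalence and homology cobordism. A homology cylinder with $\mu_1=0$ and $\beta=0$ is $Y_2$-equivalent to $H$ \cite{hab,mm}.
\end{enumerate}

Every $t\in\CT_n$ is represented by simple tree clovers for the trivial string link. For $n\geq2$, surgery on such clovers preserves Vassiliev invariants of degree two, and hence the Arf invariants of the components.

\subsection{Proof of Theorem~\ref{thmstring}}

The conditions are necessary by the last observation, together with (W6) and (W2).

Conversely, assume that $\sigma$ satisfies them. By (C1), there is a string link $\sigma'$, obtained from the trivial one by surgery on simple trees of degree $n$, such that $\mu_n(\sigma')=-\mu_n(\sigma)$. The product $\sigma\sigma'$ is $C_{n+1}$-concordant to $\sigma$. Its components have Arf invariant zero, and $\mu_j(\sigma\sigma')=0$ for $j\leq n$. By Theorem~\ref{thmarf}, its closure bounds a twisted tower of order $n+1$. By (W1), it bounds an untwisted tower of order $n$, and we conclude by (W6).

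If two string links $\sigma_1$ and $\sigma_2$ have the same Milnor invariants of length at most $n+2$ and the same Arf invariants, these invariants vanish for $\sigma_1\sigma_2^{-1}$, where the inverse is taken in the concordance group. Hence $\sigma_1$ and $\sigma_2$ are $C_{n+1}$-concordant. This proves the last assertion.
\eop

\subsection{Proof of Theorem~\ref{thmcyl}}

The conditions are necessary by (C1)--(C3). They are sufficient for $n=2$ by (C3). Assume that they are sufficient for some $n\geq2$, and let $A$ satisfy them for $n+1$. By induction, $A\in Y_n\CH$.

Identify $H$ with the exterior of the trivial string link with $2g$ strands. By (C2), there is a string link $\sigma$, obtained from the trivial one by surgery on simple trees of degree $n$, such that
$$E(\sigma)=A\cdot B\ \mbox{ in }\CH,\qquad B\in Y_{n+1}\CH .$$
The components of $\sigma$ have Arf invariant zero. Moreover, $\mu_j(\sigma)=0$ for $j\leq n$, and
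$$\mu_{n+1}(\sigma)=\mu_{n+1}(A)+\mu_{n+1}(B)\in\eta_{n+1}(\CT_{n+1}).$$
By Theorem~\ref{thmstring}, $\sigma$ is $C_{n+2}$-concordant to the trivial string link. The exterior of a concordance is a homology cobordism that is a product along the boundary. Therefore $E(\sigma)$ belongs to $Y_{n+1}\CH$, and so does $A$.

Let us deduce the graded groups. The image of $Y_n\CH$ under $\mu_n$ is $\eta_n(\CT_n)$. By the first part, the kernel of $\mu_n$ on $Y_n\CH/Y_{n+1}\CH$ injects into the cokernel of $\eta_{n+1}$, by means of $\mu_{n+1}$. This cokernel is zero for even $n$.

For $n=2j-1$, it is $\ZZ/2\otimes\SL_{j+1}$, and the injection is onto. Indeed, by (W2), any element of $\SD_{n+1}$ equals $\mu_{n+1}(\sigma)$ for some string link $\sigma$ whose closure bounds a twisted tower of order $n+1$. Then $E(\sigma)\in Y_n\CH$, by (W1) and (W6).
\eop

\section{Comparison with spin bordism}
\label{secclosed}

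This section is devoted to the proof of Theorem~\ref{thmclosed}.

\subsection{Surgery on commutators in a handlebody}

\begin{lemma}
\label{lemsurg}
Let $H$ be a handlebody, let $F=\pi_1(H)$, and let $q\geq2$. Let $(c_1,\dots,c_r)$ be a link in $H$, with arbitrary integral framings, whose components lie in $\gamma_qF$. Assume that its linking matrix $\Lambda$ is unimodular. Let $A$ be the result of the surgery, and let $G=\pi_1(A)$. Then $A$ is a homology handlebody with the same Lagrangian as $H$, and
\begin{enumerate}
\item the meridians $m_i$ of the $c_i$ belong to $\gamma_qG$,
\item $\mu_j(A)=0$ for $j<2q-2$,
\item if $\Lambda$ is even, then $\mu_{2q-2}(A)\in\eta_{2q-2}(\CT_{2q-2})$.
\end{enumerate}
\end{lemma}

\bp
The homological assertion holds because the $c_i$ are null-homologous and $\Lambda$ is unimodular.

Let $X$ be the exterior of the link in $H$. The surjection $\pi_1(X)\to F/\gamma_qF$ kills the framed longitudes. It induces a surjection $G/\gamma_qG\to F/\gamma_qF$ between free nilpotent groups of the same rank and class. Such groups are Hopfian, so this map is an isomorphism. It kills the $m_i$, which proves (1).

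The kernel of $\pi_1(X)\to F$ is normally generated by the $m_j$. The framed longitude of $c_i$ is therefore the product of a lift of $c_i$ to $\gamma_q\pi_1(X)$ and of conjugates of the $m_j^{\pm1}$. A computation in $H_1(X)$ shows that the exponent sum of $m_j$ is $\Lambda_{ij}$. Since the longitude is trivial in $G$, we have
\begin{equation}
\label{eqlong}
[c_i]+\sum_j\Lambda_{ij}[m_j]=0\quad\mbox{in }\SL_q .
\end{equation}

The abelian group $\gamma_qG/\gamma_{2q}G$ is a $\ZZ[F]$-module, through the conjugation action of $G/\gamma_qG=F/\gamma_qF$. The boundary $a_s$ of the $s$-th meridian disc of $H$ is the product of the meridians of the link at the points where the link crosses this disc. Let $g\in F$ be the word read along $c_i$ from its base point to the negative side of the disc, at such a crossing. The corresponding meridian is $g^{-1}m_i^{\pm1}g$, and the signed sum of these words $g$ is the Fox derivative $\partial c_i/\partial x_s$. Hence
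$$[a_s]=\pm\sum_i\overline{\left(\frac{\partial c_i}{\partial x_s}\right)}\cdot[m_i]\quad\mbox{in }\gamma_qG/\gamma_{2q}G ,$$
where the bar is induced by $g\mapsto g^{-1}$, and where the sign does not depend on $s$. The Fox derivatives of an element of $\gamma_qF$ lie in the $(q-1)$-th power of the augmentation ideal. Thus $a_s\in\gamma_{2q-1}G$, which proves (2).

For rooted trees $I$ and $J$ with $q$ leaves, let $h(I,J)$ be the part of the sum $\eta_{2q-2}(\langle I,J\rangle)$ that comes from the leaves of $I$. Then
$$\eta_{2q-2}(\langle I,J\rangle)=h(I,J)+h(J,I).$$
Choose a leaf of $I$, labelled $s$, and write $I=\epsilon\,[w_1,[w_2,\dots,[w_p,x_s]\dots]]$ with $\epsilon=\pm1$. This leaf contributes $\epsilon\,w_1\cdots w_p$ to the leading term of the Fox derivative with respect to $x_s$. After applying the bar and acting on $J$, we get
$$\epsilon\,(-1)^p\,[w_p,\dots,[w_2,[w_1,J]]\dots].$$
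This is the tree $\langle I,J\rangle$ rooted at the chosen leaf.

Represent each $[c_i]$ by a combination $I_i$ of rooted trees, and set $(b_{ij})=\Lambda^{-1}$. With (\ref{eqlong}), we obtain
$$\mu_{2q-2}(A)=\pm\sum_{i,j}b_{ij}\,h(I_i,I_j).$$
If $\Lambda$ is even, then so is the symmetric matrix $\Lambda^{-1}=\Lambda^{-1}\Lambda\Lambda^{-1}$. The sum is then the image under $\eta_{2q-2}$ of
$$\sum_{i<j}b_{ij}\langle I_i,I_j\rangle+\sum_i\frac{b_{ii}}2\langle I_i,I_i\rangle\ \in\ \CT_{2q-2}.$$
\eop

\subsection{Condition $(S_q)$ is sufficient}

Let $W$ be as in $(S_q)$. Choose a handle decomposition of $W$ relative to $M$, without $0$-handles or $4$-handles. Since $\pi_1(M)$ maps onto $\Gamma$, each $1$-handle is traversed once by a circle that avoids the other handles and is trivial in $\Gamma$. A spin surgery on this circle replaces the $1$-handle by a $2$-handle. It preserves the signature, and the homomorphism to $\Gamma$ extends. Treat the $3$-handles in the same way, starting from $M'$.

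We may thus assume that $W$ is the trace of a surgery on a framed link $c=(c_1,\dots,c_r)$ in $M$. The $c_i$ are trivial in $\Gamma$, so they lie in $\gamma_q\pi_1(M)$. In particular, they are null-homologous, and they have a linking matrix $\Lambda$. We have
$$H_1(M')\cong H_1(M)\oplus\mathrm{Coker}\,\Lambda .$$
Both $H_1(M)$ and $H_1(M')$ are isomorphic to the abelianization of $\Gamma$. Therefore $\Lambda$ is unimodular. It is even because $W$ is spin, and its signature is that of $W$, which is zero.

Let $H\subset M$ be one side of a Heegaard splitting of even genus. The group $F=\pi_1(H)$ maps onto $\pi_1(M)$. Hence $c$ is homotopic in $M$ to a link $c^0\subset H$ whose components lie in $\gamma_qF$. Up to isotopy, $c$ is obtained from $c^0$ by crossing changes along disjoint arcs with ends on $c^0$. Move these arcs off the spine of the other handlebody, and then into $H$. This shows that we may assume that $c\subset H$, with components in $\gamma_qF$.

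Let $A$ be the homology cylinder obtained from $H$ by surgery on $c$. For any embedding of $H$ in $S^3$, the image of $c$ has linking matrix $\Lambda$. The resulting homology sphere bounds a spin manifold of signature zero, so $\beta(A)=0$. By Lemma~\ref{lemsurg} and Theorem~\ref{thmcyl}, $A$ is $Y_{2q-2}$-cobordant to $H$. Since $M'$ is obtained from $M$ by replacing $H$ by $A$, the manifolds $M$ and $M'$ are $Y_{2q-2}$-cobordant.
\eop

\subsection{Condition $(S_q)$ is necessary}

First note that $(S_q)$ is an equivalence relation. Indeed, $H^1(W;\ZZ/2)$ maps onto $H^1(M';\ZZ/2)$, so every spin structure of $M'$ extends to $W$, and two successive cobordisms can be glued as spin manifolds. A homology cobordism satisfies $(S_q)$, by Stallings' theorem.

Call a tree {\em balanced} if it has an edge with at least $q$ leaves on each side. A linear tree of degree at least $2q-2$ is balanced. Every tree has an edge with at least a third of the leaves on each side, so every tree of degree $3q$ is balanced.

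\begin{lemma}
\label{lembal}
If $M'$ is obtained from $M$ by surgery on a balanced tree clover, then $M$ and $M'$ satisfy $(S_q)$.
\end{lemma}

\bp
Let $H$ be a regular neighborhood of the clover. In its surgery link, cancel the Hopf pairs one after the other, from the leaves towards the distinguished edge, as in \cite{hab}. Each trivalent vertex replaces two curves by their commutator. What remains is a link with two zero-framed components and linking number $\pm1$. Each component is an iterated commutator of the leaves on one side of the edge, and hence lies in $\gamma_q\pi_1(H)$.

The trace $W$ of this surgery on $M$ is spin, with signature zero. The surjection $\pi_1(M)\to\pi_1(W)$ has its kernel in $\gamma_q\pi_1(M)$. The kernel of the surjection $\pi_1(M')\to\pi_1(W)$ is normally generated by the meridians of the two components. It lies in $\gamma_q\pi_1(M')$, by Lemma~\ref{lemsurg}(1). We may therefore take $\Gamma=\pi_1(W)/\gamma_q\pi_1(W)$.
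\eop

It remains to consider a surgery on an arbitrary tree clover of degree $2q-2$. It replaces a handlebody of genus $2q$ by a homology cylinder $A\in Y_{2q-2}\CH$. Apply (C2) successively in degrees $2q-2,\dots,3q-1$, and recall that linear trees generate the groups $\CT_n$. This shows that $A$ is $Y_{3q}$-cobordant to a product of cylinders, each obtained by surgery on a linear tree of degree at least $2q-2$.

The given surgery is thus a composition of homology cobordisms, of surgeries on balanced trees, and of their inverses. Lemma~\ref{lembal} concludes the proof of Theorem~\ref{thmclosed}.
\eop

\end{document}
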